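\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{que}[prop]{Question}
\newtheorem{defn}[prop]{Definition}
\newtheorem{expl}[prop]{Example}
\newtheorem{rem}[prop]{\it Remark}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
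\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{K-stability of hypersurfaces of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the K-moduli space of quintic $n$-folds for all large $n$. Its points are quintics and $(2,5)$ complete intersections in $\bP(1^{n+2},2)$, and it is the Proj of an explicit subring of the classical ring of invariants. This subring also decides which quintics are K-semistable. In every degree $d$, we show that K-semistable limits of hypersurfaces have presentations whose size is bounded independently of the dimension, and that K-stability differs from GIT only by vanishing conditions along forms of bounded strength. The main new ingredient is a bound, uniform in the dimension, for section rings of K-semistable Fano varieties of large index.
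\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Y.~Liu and C.~Xu \cite{LX19} identified the K-moduli space of cubic threefolds with their GIT quotient. Their theorem was extended to fourfolds in \cite{Liu22} and is now available in all dimensions. Proofs were given by Kong--Shen--Zhao--Zhao and by Pan--Wu (see the account in \cite[Chapter 2]{LiuXu26}), and by \cite{SS17} it also follows from the ordinary double point gap theorem of \cite{OAI26}. In each case the essential point is that a K-semistable limit of cubics is again a cubic.

In degree $d\ge4$ the two stability notions differ: the product of a smooth quadric and a smooth form of degree $d-2$ is GIT semistable. Describing the K-moduli space in these degrees is Problem 7 of \cite{XZ26}. New limits of quartic threefolds were found in \cite{ACKLP}. K.~Liu and H.~Xu \cite{LiuXu26} studied limits of quartics in higher dimension to prove that all smooth quartics are K-stable. We know of no description of the K-moduli space for any $d\ge5$.

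\medskip

Let $3\le d\le n+1$. Denote by $\cM_{n,d}$ the reduced closure of the locus of smooth K-semistable hypersurfaces of degree $d$ in $\bP^{n+1}$ inside the K-moduli stack, and by $M_{n,d}$ its good moduli space. A limit $X$ of such hypersurfaces carries a Weil divisor $L$, the limit of the hyperplane class. An \emph{invariant} will mean an $\mathrm{SL}_{n+2}$-invariant homogeneous polynomial on the space of forms of degree $d$. Our first result settles the case of quintics of large dimension.

\begin{thm}\label{t-quintic}
There is an integer $n_0$ such that the following hold for all $n\ge n_0$. Here $q,\varphi_1,\varphi_3,\varphi_5$ denote forms of degrees $2,1,3,5$ in $x_0,\dots,x_{n+1}$.
\begin{enumerate}
\item Every K-semistable limit $(X,L)$ of smooth quintic $n$-folds is either a quintic in $\bP^{n+1}$ or a complete intersection
\[
\{q=\varphi_1y^2+\varphi_3y+\varphi_5=0\}\subset\bP(1^{n+2},2),
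\]
with $L=\cO(1)$. The stack $\cM_{n,5}$ is a smooth connected component of the K-moduli stack, and the limits of the second kind form a non-empty irreducible divisor in it.
\item Let $\cA_D$ be the space of invariants $I$ of degree $D$ such that
\[
\ord_\tau I(\varphi_1q^2+\tau\varphi_3q+\tau^2\varphi_5)\ \ge\ \frac{11n+7}{8n+16}\,D
\qquad\text{for all }q,\varphi_1,\varphi_3,\varphi_5.
\]
Then $M_{n,5}\cong\Proj\bigoplus_D\cA_D$.
\item A quintic $\{f=0\}\subset\bP^{n+1}$ is a K-semistable $\bQ$-Fano variety if and only if $I(f)\ne0$ for some $I\in\cA_D$ with $D>0$.
\end{enumerate}
\end{thm}

Some hypothesis on $n$ is necessary: the classification in (1) is false for $n=11$ (Example \ref{e-eleven}). We do not compute $n_0$.

For arbitrary degree we prove a less explicit statement, which holds in all dimensions. Given a family of hypersurfaces with limit $(X,L)$, write its equation in coordinates which specialize to a basis of $H^0(X,L)$, and scale it to have a nonzero limit. We call this limit the \emph{limiting equation}.

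\begin{thm}\label{t-all}
For every $d\ge3$ there is an integer $s=s(d)$ such that the following hold for all $n\ge d-1$. Let $\Sigma$ be the set of forms of degree $d$ which are polynomials in at most $s$ forms of smaller degree.
\begin{enumerate}
\item For every K-semistable limit $(X,L)$ of smooth hypersurfaces of degree $d$, the ring $\bigoplus_kH^0(X,kL)$ has a presentation with $n+2$ generators of degree one, at most $s$ further generators and at most $s$ relations, all of degree at most $s$.
\item If the limiting equation does not belong to $\Sigma$, then $X$ is the hypersurface that it defines.
\item The normalization of $M_{n,d}$ is $\Proj\cA$, where $\cA$ is a ring of invariants defined by conditions $\ord_\tau I(f(\tau))\ge\kappa\deg I$ along arcs with $f(0)\in\Sigma$. A hypersurface $\{f=0\}$ is a K-semistable $\bQ$-Fano variety if and only if some element of $\cA$ of positive degree is nonzero at $f$.
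\end{enumerate}
\end{thm}

The arcs and the constants $\kappa$ are specified in \eqref{e-ring}. Both theorems rest on the following bound, which needs no smoothability. It applies, for instance, to limits of Fano complete intersections of any fixed multidegree.

\begin{thm}\label{t-bound}
For every integer $c\ge0$ there is an integer $b=b(c)$ with the following property. Let $X$ be a K-semistable $\bQ$-Fano variety of any dimension $n$. Let $L$ be a Weil divisor with $-K_X\sim rL$ for a positive integer $r$, and assume
\[
r\ge n-c,\qquad h^0(X,L)\ge n-c,\qquad L^n\ge1.
\]
Put $R=\bigoplus_kH^0(X,kL)$. Then
\begin{enumerate}
\item $R$ has a homogeneous system of parameters consisting of elements of degree one and at most $b$ elements of degree at most $b$;
\item a minimal presentation of $R$ has at most $b$ generators of degree greater than one and at most $b$ relations, all of degree at most $b$.
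\end{enumerate}
\end{thm}

\begin{rem}
The idea of controlling the image of $|L|$ by the slope semistability of the tangent sheaf appears in \cite{LiuXu26}, which also compares fillings by complete intersections. Proposition \ref{p-min} is a form of the principle that K-semistable fillings minimize the CM degree (see \cite{Hat24} and the references there). We include the version we need, with a proof by relative basis type divisors in the spirit of \cite{BLXZ}. The Ananyan--Hochster theorem was used to recognize complete intersections of large dimension in \cite{ESS21}.
\end{rem}

\subsection{Outline of the proof}
For Theorem \ref{t-bound}, a Wronskian estimate shows that the image of $|L|$ has dimension $n-O(1)$. The valuative criterion then shows that the base ideal of $|L|$ has log canonical threshold $n-O(1)$. So we can cut $X$ down to a klt Fano variety of bounded dimension and apply effective base point freeness.

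By \cite{AH20}, the equations of $X$ are therefore polynomials in a regular sequence of bounded length. We compare the given family with a family of hypersurfaces or complete intersections, using two invariants $a$ and $\sigma$. K-semistability gives $a\le\beta\sigma$ with $\beta<1$, up to an error controlled below. If the equation of the second family is simple enough in terms of the regular sequence, a toric degeneration gives $\sigma\le a$, and the two families coincide. This proves Theorem \ref{t-all}(2).

For quintics, rescaling a bounded number of linear forms causes an error of relative size $O(1/n)$, so we may work modulo these forms. A quintic in variables of degree at least two either contains a variable linearly or is bilinear. In both cases we get the stronger estimate $\sigma\le\frac45a$, which absorbs the error.

\bigskip

\noindent{\bf Notation and Conventions:} We work over $\bC$ and follow \cite{KM98,Kol13}. We denote by $O$ the local ring of a point on a smooth curve, by $\tau$ a uniformizer and by $K$ the fraction field. We use the openness of K-semistability, the properness of K-moduli spaces and the ampleness of the CM line bundle on them (see \cite{XZ20,LXZ22}). The Fermat hypersurface is K-stable \cite{Zhu21}, so $\cM_{n,d}$ is non-empty. A quantity is \emph{bounded} if it is bounded in terms of $d$, or $c$, alone.

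\section{Properties of models}

\subsection{Models of a section ring}\label{s-model}
Let $X$ be a $\bQ$-Fano variety of dimension $n$ with $-K_X\sim rL$. Put
\[
R=\bigoplus_{k\ge0}H^0(X,kL),\qquad Y=\Spec R,\qquad\beta=\frac r{n+1}.
\]
The cone $Y$ is klt and Gorenstein, with $\omega_R\cong R(-r)$. If $\Delta\sim_\bQ\lambda L$ is effective, $(X,\Delta)$ is lc and $\lambda\le r$, then the cone over $(X,\Delta)$ is lc (apply \cite[Lemma 3.1]{Kol13} to a Veronese subring).

Let $\cX\to\Spec O$ be a $\bQ$-Gorenstein family of $\bQ$-Fano varieties with special fibre $X$. Suppose that the anticanonical class of the generic fibre is $r$ times a Weil divisor, and let $\cL$ be the closure of this divisor. As $X$ is prime and principal, $-K_\cX\sim r\cL$. The sheaves $\cO(k\cL)$ are Cohen--Macaulay \cite[5.25]{KM98}, so they restrict to $\cO_X(kL)$, where $L=\cL|_X$. By Kawamata--Viehweg vanishing, $\cR=\bigoplus_kH^0(\cX,k\cL)$ satisfies $\cR/\tau\cR=R$. In particular, for a limit of hypersurfaces of degree $d$, the Hilbert series of $R$ is $(1-t^d)/(1-t)^{n+2}$ and $\beta=1-\frac{d-1}{n+1}$.

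\begin{defn}
A \emph{model} is a finitely generated flat graded $O$-algebra $\cT$ with $\cT_0=O$, whose special fibre $T=\cT/\tau\cT$ is Gorenstein of dimension $m\ge2$, and whose Hilbert series $H(t)=\sum N_kt^k$ has no pole other than $t=1$.
\end{defn}

For a sequence of real numbers $e_k$, put
\[
\langle e_k\rangle=\limsup_{t\to1^-}\ (1-t)\,\frac{\sum_ke_kt^k}{H(t)}.
\]
If $e_k=(\sigma+o(1))kN_k/m$, then $\langle e_k\rangle=\sigma$.

The relative canonical module of $\cT$ has a homogeneous generator $\Omega_\cT$, unique up to a unit of $O$. For two models with the same generic fibre, define
\[
\Omega_\cT=(\text{unit})\cdot\tau^{a(\cT',\cT)}\,\Omega_{\cT'},\qquad
\sigma(\cT',\cT)=\big\langle[\cT'_k:\cT_k]\big\rangle.
\]
Here $[\cT'_k:\cT_k]$ is the relative index of lattices, equal to the length of the quotient when $\cT_k\subset\cT'_k$. Note that $\sigma(\cT,\cT')\ge-\sigma(\cT',\cT)$.

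Suppose that $\cT=O[t_i]/(F_j)$ and $\cT'=O[\tau^{-w_i}t_i]/(\tau^{-v_j}F_j)$, and that both lists of equations are regular sequences modulo $\tau$. Adjunction and the Koszul resolutions give
\begin{equation}\label{e-ci}
a(\cT',\cT)=\sum w_i-\sum v_j,\qquad
\sigma(\cT',\cT)=\sum\frac{w_i}{\deg t_i}-\sum\frac{v_j}{\deg F_j}.
\end{equation}

If $\cT$ is a domain and $\nu=\ord_E/\ord_E(\tau)$ is a divisorial valuation with $\ord_E(\tau)>0$, we put
\[
A_\cT(\nu)=\frac{1+\ord_E(\Omega_\cT\wedge d\tau/\tau)}{\ord_E(\tau)}.
\]
When $\cT$ is normal at the centre of $\nu$, this is the log discrepancy of the pair $(\Spec\cT,\Spec T)$. We always have $A_\cT(\nu)=A_{\cT'}(\nu)+a(\cT',\cT)$.

\subsection{Models with a K-semistable fibre}

\begin{prop}\label{p-min}
Let $R$ be the section ring of a K-semistable limit $(X,L)$ of hypersurfaces. Let $\cR$ be any model with special fibre $R$, and let $\cT$ be a model with the same generic fibre.
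\begin{enumerate}
\item For every divisorial valuation $v$ over $Y$ and every homogeneous basis $\{s\}$ of $R$, we have $A_Y(v)\ge\beta\langle\sum_{\deg s=k}v(s)\rangle$.
\item We have $a(\cT,\cR)\ge\beta\,\sigma(\cT,\cR)$.
\item Suppose that equality holds in (2), that the limit superior defining $\sigma$ is a limit, and that $T$ is the coordinate ring of a hypersurface in $\bP^{n+1}$. Then this hypersurface is a K-semistable $\bQ$-Fano variety.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\epsilon>0$. By \cite{BJ20}, if $k\gg0$ and $kL$ is Cartier, then for every basis $\{s_i\}$ of $R_k$ the pair
\begin{equation}\label{e-basis}
\Big(Y,\ (1-\epsilon)\frac r{kN_k}\sum_i\dv(s_i)\Big)
\end{equation}
is lc. The same follows for all $k\gg0$: multiply the basis by a bounded power of a linear form and complete it to a basis. This proves (1).

Replacing $\cT_k$ by $\tau^{-jk}\cT_k$ gives an isomorphic model, and adds $jr$ to $a$ and $j(n+1)$ to $\sigma$. So we may assume $\cR\subset\cT$. Let $\nu\ge0$ on $\cT$ be divisorial with $\nu(\tau)=1$, and let $\{s'\}$ be a homogeneous $O$-basis of $\cT$. Choose a basis $\{s_i\}$ of $\cR_k$ which diagonalizes the lattice spanned by the elements $\tau^{-\lfloor\nu(s')\rfloor}s'$ of degree $k$. Then
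\[
\sum_i\nu(s_i)\ge[\cT_k:\cR_k]+\sum_{\deg s'=k}\nu(s')-N_k.
\]
Inversion of adjunction applied to \eqref{e-basis} gives
\begin{equation}\label{e-rel}
A_\cT(\nu)+a(\cT,\cR)=A_\cR(\nu)\ge\beta\Big\langle[\cT_k:\cR_k]+\sum_{\deg s'=k}\nu(s')\Big\rangle.
\end{equation}
Take $\nu$ to be a component of the special fibre of the normalization of $\cT$. As the conductor is effective, $A_\cT(\nu)\le0$. This proves (2). Moreover, $A_\cT(\nu)=0$ for all such components only if $T$ is reduced.

In the situation of (3), \eqref{e-rel} becomes $A_\cT(\nu)\ge\beta\langle\sum\nu(s')\rangle\ge0$. The generic fibre is klt, so $T$ is reduced, $\cT$ is normal and $(\Spec\cT,\Spec T)$ is lc. Let $\fa\subset T$ be a nonzero proper homogeneous ideal, with preimage $\tilde\fa\subset\cT$. A basis compatible with the powers of $\fa$ gives
\[
A_\cT(\nu)\ge\beta\,\sigma(\fa)\,\nu(\tilde\fa),\qquad\text{where }
\sigma(\fa)=\Big\langle\sum_{j\ge1}\dim(\fa^j)_k\Big\rangle.
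\]
Some homogeneous $h\in\fa$ is nonzero on a component $B$ of $\Spec T$. The Hilbert series of $h^jT$ dominates $t^{j\deg h}H_B(t)$, so $\sigma(\fa)>0$. Since lc centres are $\bG_m$-invariant, the only one is $\Spec T$ itself. Thus the pair is plt, $T$ is klt, and $\lct(T;\fa)\ge\beta\sigma(\fa)$ by adjunction.

Let $E$ be a dreamy divisor over $\Proj T$, and let $\fa_j\subset T$ be generated by the forms vanishing to order at least $j$ along $E$. For $j$ sufficiently divisible, $\fa_j^i=\fa_{ij}$ for all $i$. Hence
\[
A(E)\ge j\lct(T;\fa_j)\ge\beta j\,\sigma(\fa_j)=\frac rd\int_0^\infty\vol(\cO(1)-uE)\,du.
\]
By \cite{Fuj19}, this inequality for dreamy divisors implies K-semistability.
\end{proof}

\subsection{Models with a simple subring}
The next estimate goes in the opposite direction.

\begin{prop}\label{p-toric}
Let $\cT\subset\cR$ be models with the same generic fibre, and assume that the special fibre $R$ of $\cR$ is reduced. Suppose that $T$ is free over a graded subring $C$, and that $\fp=C_+T$ is the preimage of a prime ideal of $R$. Assume one of the following:
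\begin{enumerate}
\item $C$ is a polynomial ring in variables of degree at least $e$, and $\kappa=1/e$;
\item $C$ is a polynomial ring in variables of degree at least two, modulo an equation $\xi_1\eta_1+\dots+\xi_\rho\eta_\rho$ in distinct variables with $\rho\ge2$, $\deg\xi_i=2$, $\deg\eta_i=3$, and $\kappa=4/5$.
\end{enumerate}
Then $T$ is a domain and $0\le\sigma(\cR,\cT)\le\kappa\,a(\cR,\cT)$. If $a(\cR,\cT)=0$, then $\cR=\cT$.
\end{prop}

\begin{proof}
Give the variables of $C$ positive integer weights. In case (2), let $\xi_1\eta_1$ and $\xi_2\eta_2$ have the same weight, smaller than that of the other terms. The associated graded ring $\Gamma$ is a Gorenstein toric ring: either a polynomial ring, or its quotient by $\xi_1\eta_1+\xi_2\eta_2$. By flatness, the induced filtration of $T$ has associated graded ring $\Gamma\otimes_\bC T/\fp$. Hence $T$ is a domain. This degeneration is trivial along $V(\fp)$, so $T$ is klt at $\fp$.

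Choose a component of $\Spec R$ through the given prime, and let $\nu$ be the order of vanishing along it on $\Spec\cR$. The centre of $\nu$ on $\Spec\cT$ contains $V(\fp)$, and $A_\cT(\nu)=a(\cR,\cT)=:a$. The pair $(\Spec\cT,\Spec T)$ is plt at $\fp$, so $a\ge0$. If $a=0$, then $\nu$ is the order of vanishing along $\Spec T$. In that case $T\to R$ is injective, and so bijective by equality of Hilbert series.

Fix $k$, and choose the weights so general that distinct monomials of $\Gamma$ of degree at most $k$ have distinct weights. Take a basis $\{s_i\}$ of $\cT_k$ such that $\{\tau^{-e_i}s_i\}$ is a basis of $\cR_k$, with $e_1\ge e_2\ge\cdots$. Then $\nu(s_i)\ge e_i$. These inequalities persist if we add to $s_i$ a $\bC$-linear combination of $s_1,\dots,s_{i-1}$. In this way we arrange that the initial terms of the reductions of the $s_i$ form a basis of $(\Gamma\otimes T/\fp)_k$.

Each initial term is a monomial times an element of $T/\fp$. So at the generic point of $V(\fp)$, the initial term of $\prod s_i$ is a unit times a monomial $\chi_k$, which does not depend on the basis. Its log canonical threshold is $1/\max_D\ord_D\chi_k$, where $D$ runs over the toric divisors of $\Spec\Gamma$. Semicontinuity of thresholds and inversion of adjunction at $\fp$ give
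\[
[\cR_k:\cT_k]\le\nu\Big(\prod_is_i\Big)\le a\cdot\max_D\ord_D\chi_k.
\]

Put $\psi_j=t^j/(1-t^j)$. If $D$ is given by a variable of degree $j$ not occurring in the equation of $\Gamma$, then $\sum_k(\ord_D\chi_k)t^k=\psi_jH(t)$. Otherwise $D$ is given by one of $\xi_1,\eta_1$ and one of $\xi_2,\eta_2$, of degrees $i,j\ge2$, and the series is $(\psi_i+\psi_j-\psi_5)H(t)$. Its poles away from $t=1$ are at most simple. So $m\ord_D\chi_k/(kN_k)$ tends to $1/j$ in the first case, and to $1/i+1/j-1/5\le4/5$ in the second. This proves the estimate.
\end{proof}

\section{Limits of hypersurfaces}

\subsection{Estimate on the section ring}

\begin{lem}\label{l-cut}
Let $Y=\Spec R$ be a Gorenstein klt cone, and let $\fb$ be the ideal generated by a subspace $W\subset R_1$. Suppose that $(Y,\fb^\lambda)$ is klt and that $0\le j<\lambda$ is an integer. Then $j$ general elements of $W$ form a regular sequence and cut out a Gorenstein klt cone $Y_j$ on which $\fb\neq0$, and $(Y_j,\fb^{\lambda-j})$ is klt. In particular, $\lct(\fb)\le\operatorname{codim}V(\fb)$.
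\end{lem}

\begin{proof}
If $\lambda>1$, Bertini's theorem on a log resolution shows that $(Y,Y_1+\fb^{\lambda-1})$ is plt. So the Cartier divisor $Y_1$ is normal. It is connected, being a cone, and $(Y_1,\fb^{\lambda-1})$ is klt by adjunction. Now use induction on $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-bound}]
By \cite{LWX21}, $X$ has a special degeneration to a K-polystable variety. By Section \ref{s-model}, it induces a flat degeneration of $R$. The hypotheses are preserved and systems of parameters lift, so for (1) we may assume that $X$ is K-polystable. Then $X$ is K\"ahler--Einstein \cite{LXZ22}, and its tangent sheaf is slope semistable with respect to $L$ \cite[Theorem A]{DGP24}.

\medskip
\emph{Step 1: the Cartier index.} Let $i$ be the index of $L$ at a point $x$. The local volume of $x$ is at least $(\frac n{n+1})^n(-K_X)^n$ by \cite{Liu18}. The local volume of the index one cover is $i$ times larger by \cite{XZ21}, and it is at most $n^n$ by \cite{LX19}. Thus
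\[
i\cdot L^n\le\Big(\frac{n+1}r\Big)^n,
\]
and the right hand side is bounded. So $L^n$ is bounded, and $\iota L$ is Cartier for a bounded integer $\iota$. If $n$ is bounded we go directly to Step 4, with $j=0$. Assume from now on that $n$ is large.

\medskip
\emph{Step 2: the image of $|L|$.} Let $\zeta$ be its dimension, and put $h=h^0(X,L)$. On the smooth locus, filter $H^0(X,L)\otimes\cO$ by the kernels of the maps to the jet bundles of $L$. The $j$-th graded piece embeds in $\Sym^j\Omega_X\otimes L$, which is semistable of slope $(1-jr/n)L^n$. Its rank $h_j$ satisfies $h_0=1$, $h_1=\zeta$ and $\sum h_j=h$. The total degree is zero, so
\[
h\ge\frac rn\sum_jjh_j\ge\frac rn(2h-2-\zeta).
\]
Hence $\zeta\ge(2-n/r)h-2$, and $n-\zeta$ is bounded.

\medskip
\emph{Step 3: the base locus.} Let $B$ be the intersection of the supports of the members of $|L|$. If $B$ is empty, then $R$ has a linear system of parameters. Otherwise let $p=\operatorname{codim}B$. On a resolution $\pi$, write $\pi^*L\sim_\bQ M+E$, where $M$ is the free moving part and $E\ge0$ is a $\bQ$-divisor with image $B$. Put $\alpha_j=(\pi^*L)^{n-j}M^j/L^n$.

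We have $\alpha_j=1$ for $j<p$, because $(\pi^*L)^{n-j}\cdot E=0$ in this range. We also have $\alpha_\zeta>0$, and $\iota^{n-\zeta}L^n\alpha_\zeta$ is an integer. The sequence $\alpha_j$ is log concave by the Khovanskii--Teissier inequalities. So $\alpha_j\ge\epsilon$ for all $j\le\zeta$, where $\epsilon=\epsilon(c)>0$.

For any prime divisor $G$ over $X$, the valuative criterion \cite{Fuj19} gives
\begin{align*}
A_X(G)&\ge\frac r{L^n}\int_0^\infty\vol(\pi^*L-uG)\,du\\
&\ge\frac{r\ord_GE}{L^n}\int_0^1\big((1-u)\pi^*L+uM\big)^n\,du
=\beta\,\ord_GE\cdot\sum_j\alpha_j.
\end{align*}
Let $\fb=R_1R$. Passing to the cone and using Lemma \ref{l-cut}, we get
\[
p\ge\lct(Y;\fb)\ge\min\big\{r,\ \beta\big(p+\epsilon(\zeta+1-p)\big)\big\}.
\]
So either $p\ge r$, or $\beta\epsilon(\zeta+1-p)\le(1-\beta)p\le c+1$. In both cases $n-p$ is bounded. Since $p\le\zeta+1$, we have $\lct(Y;\fb)\ge\beta p$, so $n-\lct(Y;\fb)$ is bounded as well.

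\medskip
\emph{Step 4: cutting down.} Choose $j<\lct(Y;\fb)$ with $j\le p-2$, $j<r$ and $n-j$ bounded. Let $Y_j=\Spec R'$ be as in Lemma \ref{l-cut}. The $\bG_m$-action on $Y_j$ is free in codimension one, and $\omega_{R'}\cong R'(j-r)$. So $X_j=\Proj R'$ is a $\bQ$-Fano variety of bounded dimension, and $R'$ is the section ring of $L|_{X_j}$.

By effective base point freeness \cite{Kol93}, an ample Cartier divisor on a $\bQ$-Fano variety has a free multiple which depends only on the dimension. We apply this to $\iota L|_{X_j}$. It gives a system of parameters of $R'$ of a bounded degree $e$, which proves (1).

The Gorenstein ring $R$ is free over the polynomial ring in these parameters. Its rank is $L^ne^{n+1-j}$, and it has a basis in degrees at most $j+e(n+1-j)-r$. Both numbers are bounded. The multiplication table of this basis is a presentation of $R$, and (2) follows.
\end{proof}

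Theorem \ref{t-all}(1) is the special case $c=d-2$.

\subsection{Small subalgebras and linear sections}
We use the following result of Ananyan and Hochster.

\begin{thm}[{\cite[Theorem B and Corollary B]{AH20}}]\label{t-AH}
Any $k$ forms of degree at most $e$ in a polynomial ring $\bC[x]$ lie in a subalgebra $\bC[g_1,\dots,g_s]$, where the $g_i$ are a homogeneous regular sequence generating a prime ideal, and $s$ is bounded in terms of $k$ and $e$ only.
\end{thm}

The ring $\bC[x]$ is then free over $\bC[g]$, and every subset of the $g_i$ generates a prime ideal.

Let $R$ be the section ring of a K-semistable limit of hypersurfaces, and let $x$ be a basis of $R_1$. We regard the minimal relations of $R$ as polynomials in the generators of degree greater than one. Their \emph{coefficients} are then a bounded number of forms in $x$ of bounded degree. If they all lie in $\bC[g]$, then the $g_i$ and the generators of degree greater than one generate a prime ideal of $R$, with quotient $\bC[x]/(g)$.

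\begin{proof}[Proof of Theorem \ref{t-all}(2)]
Let $\cR$ be the model of the family, and let $\cT=O[x]/(f)\subset\cR$ be the subring generated by $\cR_1$. The limiting equation is $f(0)$. Apply Theorem \ref{t-AH} to $f(0)$ and the coefficients of the relations of $R$, and take $s(d)$ at least as large as the number of the $g_i$.

If $f(0)\notin\Sigma$, then some $g_i$ of degree $d$ occurs in $f(0)$. So $C=\bC[g]/(f(0))$ is a polynomial ring. Put $a=a(\cR,\cT)$ and $\sigma=\sigma(\cR,\cT)$. Proposition \ref{p-toric} gives $0\le\sigma\le a$, and Proposition \ref{p-min} gives $a\le\beta\sigma$. Since $\beta<1$, we get $a=0$, and therefore $\cR=\cT$.
\end{proof}

For quintics we must also cut by linear forms which are not general.

\begin{lem}\label{l-linear}
Fix $d$ and $w$, and let $n$ be large in terms of them. Then a basis of any $w$-dimensional subspace $W\subset R_1$ is a regular sequence. The ring $\bar R=R/WR$ is reduced, and its nonzero homogeneous elements of degree at most two are not zero divisors.
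\end{lem}

\begin{proof}
We use induction on $w$, the case $w=0$ being clear. By induction $W$ is spanned by a regular sequence, so $R$ is free over $\bC[W]$. Take a basis of $R$ formed by the products of monomials in $W$ with lifts of a basis of $\bar R$. Proposition \ref{p-min}(1) gives $\lct(WR)\ge\beta w>w-\frac12$. By Lemma \ref{l-cut}, $w-1$ general elements of $W$ cut out a normal variety on which one more has threshold greater than $\frac12$. Hence $\bar R$ is generically reduced, and it is reduced because it is Cohen--Macaulay.

Suppose that an element $h$ of degree $e\le2$ vanishes on a component $B_1$ of $\Spec\bar R$, but not on another component $B_2$. The cone $Y$ is regular at the generic point of $B_1$, so $v=\ord_{B_1}$ has $A_Y(v)=w$. Choose the basis of $\bar R$ compatible with the ideals $h^j\bar R$, and lift its members in $h^j\bar R$ to $h^jR$. The Hilbert series of $h^j\bar R$ dominates $t^{ej}H_{B_2}(t)$. So Proposition \ref{p-min}(1) gives
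\[
w\ge\beta\Big(w+\frac{\deg B_2}{ed}\Big),\qquad\text{where }\deg B_2=\lim_{t\to1}(1-t)^{\dim B_2}H_{B_2}(t).
\]
Among the parameters of Theorem \ref{t-bound}(1), some $\dim B_2$ are algebraically independent on $B_2$. Hence $\deg B_2\ge b^{-b}$. Since $\beta\to1$, this is a contradiction for large $n$.
\end{proof}

\subsection{Limits of quintics}
In this subsection $d=5$ and $n$ is large. Let $\cR$ be the model of a family of smooth quintics with K-semistable limit.

Lift a minimal presentation of $R$ to one of $\cR$. We write $x,y,z,u,v$ for the lists of generators of degrees $1,2,3,4,5$; at this stage there may be generators of higher degree too. The coefficients of the variables $u_j$ in the quintic relations of $\cR$ are linear forms. Let $\cW_0\subset\cR_1$ be the saturation of their span.

Apply Theorem \ref{t-AH} to a basis of $\cW_0/\tau\cW_0$ together with the coefficients of the relations of $R$. Let $W$ be the span of the linear forms among the $g_i$, and lift it to a direct summand $\cW\supset\cW_0$ of $\cR_1$. Its rank $w$ is bounded. So we may assume that Lemma \ref{l-linear} applies and that
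\begin{equation}\label{e-n}
n+1>64w.
\end{equation}
A bar denotes reduction modulo $\cW$ or $W$. Since $W$ is spanned by a regular sequence, $\bar\cR$ is a model, and the minimal relations of $R$ restrict to minimal relations of $\bar R$.

\begin{lem}\label{l-count}
Let $n_j$ and $\rho_j$ be the numbers of minimal generators and relations of $R$ in degree $j$. Then $\rho_j=n_j$ for $j=2,3,4$, and $\rho_5=n_5+1$. Modulo $W$, the relations of degrees $2$ and $3$ are independent linear combinations of the $g_i$.
\end{lem}

\begin{proof}
The relations of $\bar R$ lie in the polynomial ring in the nonlinear $g_i$ and the generators of degree greater than one. All its variables have degree at least two. So the relations of degrees $2$ and $3$ are linear in these variables. By minimality they are independent and involve only the $g_i$.

Modulo them we obtain another polynomial ring with no elements of degree one. There the relations of degrees $4$ and $5$ have no syzygies in degree at most $5$. By freeness over $\bC[g]$, the same holds after adjoining the variables $x$. Therefore the Hilbert series of $R$ is congruent to
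\[
(1-t)^{-n-2}\prod_{j=2}^5(1-t^j)^{\rho_j-n_j}\pmod{t^6}.
\]
Now compare with $(1-t^5)(1-t)^{-n-2}$.
\end{proof}

\begin{prop}\label{p-ci}
The ring $R$ is generated by $x,y,z$. It is a complete intersection of $n_2$ quadrics, $n_3$ cubics and one quintic.
\end{prop}

\begin{proof}
The generic fibre of $\cR$ is generated in degree one, and $\rho_4=n_4$. So the matrix of coefficients of the $u_j$ in the quartic relations is invertible over $K$. After changes of bases over $O$, these relations read
\[
Q_j(x,y,z)=\tau^{m_j}u_j,\qquad m_j\ge1.
\]
Put $\mu=\max m_j$, with $\mu=0$ if $n_4=0$. Since $\rho_5=n_5+1$, some primitive $O$-linear combination of the quintic relations does not involve $v$. It has the form
\[
F=F'(x,y,z)+\sum_j\ell_ju_j,\qquad\ell_j\in\cW.
\]

Put $\cW'=\tau^{-\mu}\cW$. Let $\cT'$ be the quotient of the polynomial ring $O[\cW',x,y,z]\subset K[x,y,z]$ by the quadratic and cubic relations of $\cR$ and by
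\[
F'+\sum_j(\tau^{-\mu}\ell_j)\,\tau^{\mu-m_j}Q_j.
\]
Put $\bar\cT=\cT'/\cW'\cT'$. It is defined by the quadratic and cubic relations and by $F'$, all taken modulo $\cW$.

By Lemma \ref{l-count}, the special fibre $\bar T$ is free over a ring $C=P/(\Phi)$. Here $P$ is a polynomial ring in variables of degree at least two, namely $y$, $z$ and the remaining $g_i$, and $\Phi$ is the image of $F'$. We have $\Phi\ne0$, because $F$ reduces to a minimal relation of $\bar R$. Hence $\tau$, a basis of $\cW'$ and the equations of $\cT'$ together form a regular sequence. So $\cT'$ is a model with the Hilbert series of $R$, and the surjection $\cT'\otimes K\to\cR\otimes K$ is an isomorphism. In particular $\bar\cT\subset\bar\cR$ are models with the same generic fibre.

If $\Phi$ contains a variable of degree five, then $C$ is a polynomial ring. Otherwise $\Phi$ is a bilinear form in the variables of degrees two and three. It cannot have rank one: the map $P\to\bar R$ is injective in degrees at most three, so we would obtain a zero divisor of degree two, contradicting Lemma \ref{l-linear}. Thus Proposition \ref{p-toric} applies. With $a=a(\bar\cR,\bar\cT)$ and $\sigma=\sigma(\bar\cR,\bar\cT)$, it gives
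\begin{equation}\label{e-1}
0\le\sigma\le\tfrac45a.
\end{equation}

Suppose $\mu>0$, and take $Q=Q_j$ with $m_j=\mu$. By minimality, $Q$ is nonzero in the domain $\bar T$. Also $\tau^{-i\mu}Q^i\bar\cT\subset\bar\cR$ for all $i$. A basis compatible with the powers of $Q$ gives
\begin{equation}\label{e-2}
\sigma\ge\mu/4,
\end{equation}
which is also true when $\mu=0$.

We now compare $\cT'$ with $\cR$. Taking residues along $\cW'$ and $\cW$ gives $a(\cT',\cR)=w\mu-a$. For the $\cW$-adic filtration of the common generic fibre, the graded lattices of the two models are $\bar\cT\otimes\Sym\cW'$ and $\bar\cR\otimes\Sym\cW$. Hence $\sigma(\cT',\cR)\ge w\mu-\sigma$. Proposition \ref{p-min}(2) therefore gives $a-\beta\sigma\le(1-\beta)w\mu$. Together with \eqref{e-1} and \eqref{e-2}, this yields
\[
\frac\sigma4\ \le\ a-\beta\sigma\ \le\ \frac{4w\mu}{n+1}\ \le\ \frac{16w}{n+1}\,\sigma.
\]
By \eqref{e-n} we get $\sigma=0$, and then $a=0$. So $\bar\cR=\bar\cT$ by Proposition \ref{p-toric}. Since $R$ and $\bar R$ have the same nonlinear generators and the same number of relations in each degree, the assertion follows.
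\end{proof}

\begin{prop}\label{p-25}
We have $n_3=0$ and $n_2\le1$.
\end{prop}

\begin{proof}
We apply Proposition \ref{p-min}(2) to the constant model $R\otimes O$, and compute with \eqref{e-ci}. Let $F$ now denote the quintic equation of $R$. The quadrics and cubics do not involve $z$. They generate a prime ideal $J$, being part of a homogeneous regular sequence which generates a prime ideal.

Suppose $n_3>0$. Write $F=pz_1+F''$, where $p=p(x,y)$ has degree two and $F''$ does not involve $z_1$. If $p\in J$, we may assume $p=0$. Replacing $z_1$ by $Z=\tau z_1$ then gives a model with $a=-1$ and $\sigma=-\frac13$. If $p\notin J$, introduce also $Y'=p/\tau$. The equations $J$, $p-\tau Y'$ and $Y'Z+F''$ form a regular sequence modulo $\tau$. They define a model with $a=0$ and $\sigma=\frac12-\frac13$. In both cases $a<\beta\sigma$, a contradiction.

So $n_3=0$, and
\[
F=\sum\ell_{ij}y_iy_j+\sum c_iy_i+\varphi_5,
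\]
where $\ell_{ij}\in W$ by the choice of $W$. Let $e\in\{0,1\}$ be the degree in $y$ of $F$ modulo $(W,J)$. If $e=0$, we alter $F$ by an element of $J$ so that all $c_i$ lie in $(W)$. Replace $W$ by $\tau^{-2}W$, each $y_i$ by $\tau y_i$, and $F$ by $\tau^eF$. The ring $\bC[x]/(W,J)$ is a domain by Lemma \ref{l-count}, so the new equations form a regular sequence modulo $\tau$. Therefore
\[
0\le a-\beta\sigma=2w(1-\beta)-n_2\Big(1-\frac\beta2\Big)+e\Big(1-\frac\beta5\Big).
\]
If $n_2\ge2$, the right hand side is at most $\frac{8w}{n+1}-\frac15$, which is negative by \eqref{e-n}.
\end{proof}

\subsection{K-moduli of hypersurfaces via invariants}

\begin{proof}[Proof of Theorem \ref{t-all}(3)]
Consider models of a smooth hypersurface over $K$ which come either from a hypersurface over $O$ or from a family of $\bQ$-Fano varieties. For such a family, $K_{\cX/O}=-r\cL+\Lambda$, where $\Lambda$ is the line bundle on the base generated by $\Omega$. The CM line bundle is the Deligne pairing $-\langle-K_{\cX/O},\dots,-K_{\cX/O}\rangle$.

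Complete the base to a projective curve and change the model at one point. Then $\deg\Lambda$ changes by $a$. By asymptotic Riemann--Roch, the limit defining $\sigma$ exists and $\cL^{n+1}$ changes by $d\sigma$. So the two CM lattices have relative index $(n+1)r^nd\,(a-\beta\sigma)$.

On families of hypersurfaces, the CM line bundle is a positive multiple of the GIT polarization. For two hypersurface models, \eqref{e-ci} reads
\[
a-\beta\sigma=\Big(1-\frac\beta d\Big)\Big(\frac d{n+2}\sum w_i-v\Big),
\]
and the last factor is the change in $\ord_\tau I(f)/\deg I$.

An invariant $I$ of sufficiently divisible degree $D$ thus defines a rational section $s_I$ of a power of the CM line bundle on $\cM_{n,d}$. Let $\cR$ be a model of a smooth hypersurface with K-semistable special fibre, and let $\cT=O[x]/(f)$ be any hypersurface model with the same generic fibre. The preceding computations give
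\begin{equation}\label{e-ord}
\ord_\tau I(f)=\ord_\cR(s_I)+D\,\kappa(\cT,\cR),\qquad
\kappa(\cT,\cR)=\frac{a(\cT,\cR)-\beta\sigma(\cT,\cR)}{1-\beta/d}.
\end{equation}
Here $\kappa(\cT,\cR)\ge0$ by Proposition \ref{p-min}. Let $\cT_\cR=O[x]/(f_\cR)$ be the subring generated by $\cR_1$, and define
\begin{equation}\label{e-ring}
\cA_D=\big\{I:\ \ord_\tau I(f_\cR)\ge D\,\kappa(\cT_\cR,\cR)\text{ for all such }\cR\big\}.
\end{equation}
By Theorem \ref{t-all}(2), the condition is vacuous unless $f_\cR(0)\in\Sigma$. By \eqref{e-ord}, $I\in\cA_D$ if and only if $s_I$ is regular on the normalization of $\cM_{n,d}$.

Conversely, a regular section on the normalization defines a rational invariant $I$. Any arc of hypersurfaces with smooth K-semistable generic fibre has a K-semistable model after a finite base change. So \eqref{e-ord} shows that $I$ has no poles. Hence a Veronese subring of $\cA=\bigoplus\cA_D$ is the section ring of an ample line bundle on the normalization of $M_{n,d}$.

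If $\{f=0\}$ is K-semistable, ampleness provides $I\in\cA$ of positive degree with $I(f)\ne0$. Suppose conversely that such an $I$ exists. Take a general arc through $f$ and, after a base change, a K-semistable model $\cR$ of it. Both terms on the right of \eqref{e-ord} are non-negative, so both vanish. Now apply Proposition \ref{p-min}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-quintic}]
Propositions \ref{p-ci} and \ref{p-25} give the classification in (1). Consider the affine space of equations
\[
q-\alpha y=\varphi_1y^2+\varphi_3y+\varphi_5=0\qquad(\alpha\in\bC),
\]
and its open subset $U$ of K-semistable complete intersections. By the classification, $U$ maps onto $\cM_{n,5}$.

We claim that the map from $U$ to the K-moduli stack is smooth. For $X$ in $U$, let $X^\circ$ be obtained by removing the point $\{x=0\}$ if it lies on $X$. By depth, $H^i(X^\circ,kL)=0$ for $i=1,2$ and all $k$. So on any infinitesimal deformation of $X$, the line bundle $L|_{X^\circ}$ extends uniquely, and its section ring is a flat deformation of $R$. This ring is obtained by perturbing the two equations. Its Proj agrees with the given deformation over $X^\circ$, hence everywhere. This proves the claim. Thus $\cM_{n,5}$ is smooth, irreducible, open and closed.

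The divisor $\{\alpha=0\}$ meets $U$. Otherwise every invariant would satisfy \eqref{e-ring}, and every GIT semistable quintic would be K-semistable. This fails for the product of a smooth quadric and a smooth cubic, which is GIT semistable because Hilbert--Mumford weights add under products. This completes the proof of (1).

Every $s_I$ is regular where $\alpha\neq0$. So in \eqref{e-ring} it suffices to test general arcs transverse to the irreducible divisor $\{\alpha=0\}$, namely
\[
\cR=O[x,y]/(q-\tau y,\ \varphi_1y^2+\varphi_3y+\varphi_5),\qquad
f_\cR=\varphi_1q^2+\tau\varphi_3q+\tau^2\varphi_5.
\]
The model $\cT_\cR$ is obtained by multiplying $y$ by $\tau$ and the quintic equation by $\tau^2$. By \eqref{e-ci}, $a=1$ and $\sigma=-\frac1{10}$. Since $\beta=\frac{n-3}{n+1}$,
\[
\kappa(\cT_\cR,\cR)=\frac{1+\beta/10}{1-\beta/5}=\frac{11n+7}{8n+16}.
\]
The resulting condition holds for general $q,\varphi_1,\varphi_3,\varphi_5$ if and only if it holds for all of them. Now (2) and (3) follow from Theorem \ref{t-all}(3).
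\end{proof}

\section{Discussions}

It is natural to hope that Theorem \ref{t-quintic} holds for all Fano quintics. The following example shows that it does not.

\begin{expl}\label{e-eleven}
Let $Q=\{x_1x_2=x_3x_4\}\subset\bA^4$. Let $Z=\{u_1+\dots+u_5=0\}\subset\bA^7$, where
\[
u_1=\ell_1y_1^2,\qquad u_2=\ell_2y_2^2,\qquad u_i=\ell_i^5\quad(i=3,4,5).
\]
Give the $y_i$ degree two and all other variables degree one. Then $Y=Q\times Q\times Z$ is the cone over a $(2,2,5)$ complete intersection $X\subset\bP(1^{13},2,2)$. Perturbing the equations shows that $X$ is a limit of smooth quintic elevenfolds. Its section ring needs two generators of degree two. We check that $X$ is K-semistable; here $\beta=\frac23$.

Let $\psi\colon Z\to B=\{\sum u_i=0\}\cong\bA^4$ be the map given by the $u_i$, and put $U_i=\{u_i=0\}\subset B$. The tori of the two quadrics act on $Y$, and so does the diagonal group $\bG_m^2\times\mu_5^3$ fixing the $u_i$. By \cite{Zhu21}, it suffices to test invariant valuations. Each isotypic component of $\cO(Y)$ is a free $\cO(B)$-module generated by a monomial. So an invariant valuation is compatible with a basis formed by these monomials times a homogeneous basis of $\cO(B)$.

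We average the exponents of the monomials and use the K-semistability of $\bP^3$. Up to an arbitrarily small error, the boundary in \eqref{e-basis} is then the sum of the reduced toric boundaries of the two quadrics and of
\[
\Delta=\tfrac23\Big(\tfrac45\dv(\ell_1\ell_2)+\tfrac1{10}\dv(y_1y_2)+\tfrac15\psi^*D\Big),
\]
where $(B,D)$ is lc. The map $\psi$ is a base change of a toric morphism, and the toric canonical bundle formula gives
\[
K_Z+\Delta=\psi^*\Big(K_B+\tfrac8{15}(U_1+U_2)+\tfrac45(U_3+U_4+U_5)+\tfrac2{15}D\Big),
\]
where $(Z,\Delta)$ is lc if the pair on $B$ is. The boundary on $B$ is a convex combination of $D$ and $\frac8{13}(U_1+U_2)+\frac{12}{13}(U_3+U_4+U_5)$. The latter is a general hyperplane arrangement in $\bA^4$ of total weight $4$, so it is lc.

Hence $(Z,\Delta)$ is lc. As $\dv(y_1)$ contains the singular locus of $Z$, this also shows that $Z$ is klt. So $X$ is a K-semistable $\bQ$-Fano variety.
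\end{expl}

\begin{que}
What is the least $n_0$ in Theorem \ref{t-quintic}? The example shows that $n_0\ge12$. Our upper bound passes through Theorem \ref{t-AH} and is presumably far from optimal.
\end{que}

For $d\ge6$ we have not made the conditions \eqref{e-ring} explicit. Already for sextics, the equation $\Phi$ in the proof of Proposition \ref{p-ci} can contain an arbitrary cubic form in the variables of degree two, and Proposition \ref{p-toric} no longer covers all cases.

\begin{que}
For large $n$, is the section ring of every K-semistable limit of sextic $n$-folds generated in degrees at most three?
\end{que}

\end{document}
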